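\documentclass[reqno,10pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\fq}{\mathfrak q}
\newcommand{\dr}{\mathsf d}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title[Four two-dimensional particles]{Absence and presence of the Efimov effect\\ in systems of four two-dimensional particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
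We prove that a virtual level of three particles in the plane is an eigenvalue unless all three pairs are critical. We then classify the discrete spectrum of four planar particles with arbitrary masses and short-range interactions, up to one borderline value of a constant. If the pairs are subcritical, the discrete spectrum is finite. This settles the case left open by Barth, Bitter and Vugalter. Their hypothesis on the pairs cannot be dropped, since there is a smooth, compactly supported pair potential for which four bosons exhibit the Efimov effect. Whenever four bosons exhibit it, the number of eigenvalues below $E$ is asymptotic to $\pi^{-1}(\frac{27}{2}|\ln|E||)^{1/2}$, as predicted by Nishida.
\end{abstract}
\maketitle

\section{Introduction}

Three particles in $\R^3$ with short-range interactions can have infinitely many bound states although no pair of them is bound. This happens when at least two pairs have a virtual level, that is, are on the verge of binding. The effect was found by V.~Efimov \cite{Ef} and proved by D.~Yafaev \cite{Ya}. A.~Sobolev \cite{So} showed that the number $N(E)$ of eigenvalues below $E<0$ grows like a multiple of $|\ln|E||$. S.~Vugalter and G.~Zhislin \cite{VZ} discovered that the effect disappears when the virtual levels are eigenvalues. The same mechanism underlies the results on its absence for four or more particles in $\R^3$ \cite{Gr,BBV1}.

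Low dimensions were treated by S.~Barth, A.~Bitter and S.~Vugalter \cite{BBV}. Their main theorem concerns $N$ particles with nonzero pair potentials and essential spectrum $[0,\infty)$. It says that the discrete spectrum is finite for $N\ge4$ on the line and for $N\ge5$ in the plane, provided that no cluster of fewer than $N-1$ particles has a virtual level. Four particles in the plane were left out, because virtual levels of three planar particles were not known, and not expected, to be eigenvalues. It also remained open whether the proviso on small clusters is needed.

In the physics literature, Y.~Nishida \cite{Ni} predicted that four planar bosons with a resonant three-body force and no two-body force have eigenvalues $E_n$ with $\ln|E_n|\sim-2(\pi n)^2/27$. He also argued that a two-body interaction ends this sequence. Y.~Horinouchi \cite{Ho} extended the computation to unequal masses. Recently J.~Rau and M.~Schulz \cite{RS} proved that Nishida's model has infinitely many eigenvalues. Their theorem concerns pure three-body forces and does not give the asymptotics.

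We treat four planar particles with two- and three-body forces, and allow virtual levels in all clusters. Our results are the following.
\begin{itemize}
\item The theorem of \cite{BBV} holds for four particles in the plane (Corollary \ref{cor:abs}).
\item It is false without the proviso on small clusters, even for bosons with pair forces only (Theorem \ref{thm:ex}).
\item For identical particles there is a necessary and sufficient condition for the Efimov effect, and Nishida's law holds whenever the effect occurs. See Table \ref{tab} and Corollary \ref{cor:bos}.
\item For distinct particles, $N(E)$ is bounded or has the order $|\ln|E||^{1/2}$, $|\ln|E||^{1/4}$ or $\ln|\ln|E||$, according to an explicit criterion (Theorem \ref{thm:main}). At one borderline value of a constant we obtain only $N(E)=o(\ln|\ln|E||)$.
\end{itemize}

\begin{table}[h]
\begin{tabular}{lllc}
\hline
\textbf{Pairs}&\textbf{Triples}&\textbf{Discrete spectrum}&\textbf{Earlier proof}\\ \hline
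subcritical&critical or not&finite&none for critical triples\\
critical&subcritical&finite&\\
critical&critical&$N(E)\sim\frac1\pi(\frac{27}2|\ln|E||)^{1/2}$&infinitude, no pair forces \cite{RS}\\ \hline\\
\end{tabular}
\caption{Four identical bosons in the plane. The terms are those of Definition \ref{df}.}\label{tab}
\end{table}

We first divide out a Jastrow factor \cite{Ja}, the product of the zero-energy solutions of the pairs. What remains of the interaction is a small perturbation of a weighted Laplacian, in the sense of Y.~Pinchover and M.~Murata (see \cite{Pi}). This gives the exact decay of the three-particle threshold state. For four particles we localize in cones, as in \cite{VZ,BBV}, and solve the scale-invariant limit problem explicitly. The outcome is a system of ordinary differential operators in $\ln|x|$. The attraction in this system is the conspiracy of potential wells of M.~Klaus and B.~Simon \cite{KS}.

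Section \ref{s:3} deals with two and three particles. Section \ref{s:4} states the four-particle results and proves the reduction to one dimension. Section \ref{s:one} treats systems with exactly one resonant triple, and Section \ref{s:ex} constructs the example. Appendix \ref{app} collects the facts about the weights.

\section{Virtual levels of systems of two and three two-dimensional particles}\label{s:3}

\subsection{Notation and assumptions}
Consider four particles with masses $m_i>0$ and total mass $m$. Equip $X=\{x\in(\R^2)^4:\sum m_ix_i=0\}\cong\R^6$ with the scalar product $\sum m_i\,x_i\cdot x_i'$. Lengths and derivatives refer to this scalar product. Pairs are denoted by $\alpha,\beta$ and triples by $a,b$. Let $y_\alpha\in\R^2$ and $q_a\in\R^4$ be the orthogonal projections of $x$ onto the spaces of relative positions in $\alpha$ and in $a$. Write $x=(q_a,\xi_a)$ with $\xi_a\in\R^2$, and $\Pi_a=\{q_a=0\}$.

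If $\alpha\ne\beta$ lie in $a$, then $(y_\alpha,y_\beta)$ are linear coordinates on $\R^4$. If $\alpha\not\subset a$, then $(q_a,y_\alpha)$ are linear coordinates on $X$. Disjoint pairs have orthogonal variables. We study
\[
H=-\Delta+\sum_\alpha V_\alpha(y_\alpha)+\sum_aV_a(q_a),\qquad
H_a=-\Delta_{q_a}+\sum_{\alpha\subset a}V_\alpha+V_a,\qquad h_\alpha=-\Delta_{y_\alpha}+V_\alpha .
\]
Throughout the paper the potentials are real and, for some $\nu\in(0,1)$,
\begin{equation}\label{ass}
V_\alpha\in L^2_{\rm loc}(\R^2),\quad V_a\in L^\infty(\R^4),\quad V_\alpha,V_a=O(|\cdot|^{-2-\nu})\text{ at infinity},\quad H_a\ge0 .
\end{equation}
Any of the potentials may vanish. By the HVZ theorem, $h_\alpha\ge0$ and the essential spectrum of $H$ is $[0,\infty)$.

All functions are real. We put $\br y=1+|y|$ and $\ell(y)=\ln(e+|y|)$. The symbols $\lesssim$ and $\asymp$ denote one- and two-sided bounds up to constants. For the quadratic form $Q$ of $H$ and a positive function $\Theta$ we use the ground state representation
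\begin{equation}\label{gsr}
Q[\Theta v]=\int\Theta^2|\nabla v|^2+\int(\Theta H\Theta)\,v^2 .
\end{equation}

\begin{df}\label{df}
A pair or triple is \emph{subcritical} if its Hamiltonian is bounded below by a continuous function $U\ge0$, $U\not\equiv0$. Otherwise it is \emph{critical}. We denote by $k_a$ the number of subcritical pairs in $a$, and by $s$ the total number of subcritical pairs.
\end{df}

\subsection{Two particles}
The following lemma is essentially known, cf.\ \cite{Mu}.

\begin{lem}\label{lem:2}
The equation $h_\alpha f=0$ has a positive solution $f_\alpha\in H^2_{\rm loc}$ such that, for some $\delta\in(0,\nu)$ and $|y|\to\infty$,
\begin{align*}
f_\alpha&=1+O(|y|^{-\delta}),&\nabla f_\alpha&=O(|y|^{-1-\delta})&&\text{if $\alpha$ is critical},\\
f_\alpha&=\ln|y|+O(1),&\nabla f_\alpha&=O(|y|^{-1})&&\text{if $\alpha$ is subcritical}.
\end{align*}
The pair is critical if and only if $V_\alpha=0$ or $h_\alpha$ has a virtual level, i.e.\ $h_\alpha+\eps\Delta$ has negative spectrum for every $\eps\in(0,1)$.
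\end{lem}

\begin{proof}
A positive solution $f$ exists by the Allegretto--Piepenbrink theorem \cite{Si}. By Harnack's inequality it is comparable to its circular mean $\bar f$ for large $|y|$. Thus $(r\bar f')'=O(r^{-1-\nu}\bar f)$, and Gronwall's lemma gives $f=O(\ln|y|)$. By Liouville's theorem, $f$ differs from the logarithmic potential of $V_\alpha f$ by a constant. Hence
\[
f=c_1\ln|y|+c_0+O(|y|^{-\delta}),\qquad\nabla f=c_1y|y|^{-2}+O(|y|^{-1-\delta}).
\]
If $c_0=c_1=0$, two integrations from infinity give $\sup_{[r,\infty)}\bar f\lesssim r^{-\nu}\sup_{[r,\infty)}\bar f$, which is impossible.

If $c_1=0$, multiplying $f$ by logarithmic cutoffs gives functions that converge locally to $f$ and whose energy tends to zero. So $\alpha$ is critical, and $h_\alpha$ has a virtual level unless $f$ is constant. If $c_1>0$, Hardy's inequality in the variable $\ln|y|$ and a local Sobolev inequality give $\int(|\nabla f|^2+\br y^{-2})u^2\lesssim\int f^2|\nabla u|^2$ for $u\in C_0^\infty$. So $\alpha$ is subcritical and $h_\alpha\gtrsim-\Delta$.
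\end{proof}

Put $\dr_\alpha=\nabla\ln f_\alpha$, $J_a=\prod_{\alpha\subset a}f_\alpha$, $J=\prod_\alpha f_\alpha$ and $J^a=J/J_a$. Then
\begin{equation}\label{W}
H_aJ_a=W_aJ_a,\qquad HJ=WJ,\qquad W_a=V_a-\sum_{\alpha\neq\beta\subset a}\dr_\alpha\cdot\dr_\beta,\qquad W=\sum_aW_a .
\end{equation}
The function $\omega(y)=\br y^{-1}\ell(y)^{-1}+\sum_\alpha|\dr_\alpha(y)|$ on $\R^2$ lies in $L^p_{\rm loc}$ for all $p<\infty$ and is $O(|y|^{-1}\ell(y)^{-1})$ at infinity. We have
\begin{equation}\label{Wb}
|W_a|\lesssim\sum_{\alpha\ne\beta\subset a}\omega(y_\alpha)\,\omega(y_\beta).
\end{equation}

\subsection{Three particles}

\begin{thm}[Threshold states of three particles]\label{thm:3}
Let $k=k_a$ and $\Gamma(q)=\br q^{-2}\ell(q)^{-2k}$. There is a positive solution $\Phi_a=J_ag_a$ of $H_a\Phi_a=0$ with the following properties.
\begin{enumerate}
\item[\textbf{(i)}] If $a$ is subcritical, then $g_a(q)\to1$ as $|q|\to\infty$.
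\item[\textbf{(ii)}] If $a$ is critical, then $g_a(q)/\Gamma(q)\to1$ as $|q|\to\infty$. The functions $g_a(\rho z)/\Gamma(\rho)$ converge to $|z|^{-2}$ as $\rho\to\infty$ also in the $H^1$ norm with weight $w_\rho(z)=J_a(\rho z)^2(\ln\rho)^{-2k}$, on compact subsets of $\R^4\setminus\{0\}$.
\item[\textbf{(iii)}] If $a$ is critical and $k\ge1$, then $\Phi_a\in L^2$, so zero is an eigenvalue of $H_a$. If $a$ is critical and $k=0$, then $\int_{|q|<\rho}\Phi_a^2\sim2\pi^2\ln\rho$.
\item[\textbf{(iv)}] Let $a$ be critical, and let $\bar v$ be the mean of $v$ over $\{|q|<1\}$ with weight $\Phi_a^2$. For $r\ge2$,
\begin{equation}\label{H}
\int_{|q|<r}\br q^{-2}\Phi_a^2|v-\bar v|^2\lesssim\int_{|q|<r}\Phi_a^2|\nabla v|^2 .
\end{equation}
If $v=0$ for $|q|\ge r$, then
\begin{equation}\label{D}
\int\Phi_a^2v^2\lesssim r^2\ell(r)^7\int\Phi_a^2|\nabla v|^2 .
\end{equation}
\end{enumerate}
\end{thm}

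\begin{rem}
\textbf{(i)} Suppose that $V_a=0$, all $V_\alpha\neq0$, and $H_a$ has a virtual level in the sense of \cite{BBV}. Then $k=3$, and by \cite[Theorem B.1]{BBV} the operator $H_a-\eps(1+|q|^2\ln^2|q|)^{-1}$ has negative spectrum for all $\eps>0$. By Step 1 below and Lemma \ref{lem:A}(iii), $a$ is critical. So this virtual level is an eigenvalue, contrary to the expectation in \cite{BBV}.

\textbf{(ii)} For $k=3$, the function $\Phi_a$ has size $|q|^{-2}\ln^{-3}|q|$ in generic directions. This order appears in the formal expansion of J.~Liang, H.~Yu and S.~Tan \cite{LYT}.
\end{rem}

\begin{proof}[Proof of Theorem \ref{thm:3}]
We drop the index $a$. Let $d\mu=J^2dq$. The operator $\cL$, its Green operator $\G$ and the norms $K_R$ are defined in Appendix \ref{app}. Let $D$ be the completion of $C_0^\infty(\R^4)$ in the norm $\|\nabla u\|_{L^2(\mu)}$. By Lemma \ref{lem:A}(iii), $D\subset H^1_{\rm loc}$.

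\emph{Step 1.} By \eqref{W}, the form of $H_a$ at $Ju$ is $\int(|\nabla u|^2+Wu^2)\,d\mu$. By Lemma \ref{lem:A}(iii),(iv) and Rellich's theorem, the form of $W$ is compact on $D$. So either the whole form is coercive on $D$ and $a$ is subcritical, or it has a kernel and $a$ is critical. The kernel contains $|g|$ together with $g$. By Harnack's inequality it is therefore spanned by a positive function.

\emph{Step 2.} Let $U\in L^p$, $p>2$, have compact support. By Lemma \ref{lem:A}(i),(ii),
\begin{equation}\label{GG}
\G(q,z)\asymp\Gamma(q)\quad\text{for }|q|\ge1,\ |z|\le|q|/2,\qquad\text{and}\qquad\Gamma(z)\,d\mu(z)\lesssim|z|^{-2}dz .
\end{equation}
Hence $|\G U|\lesssim\Gamma$ and $\G\one_{\{|q|<1\}}\asymp\Gamma$. We claim that $\G U/\Gamma\to(4\pi^2)^{-1}\int U\,d\mu$ at infinity.

Put $u_\rho(z)=(\G U)(\rho z)/\Gamma(\rho)$. On compact sets, $w_\rho$ is bounded, tends to $1$ almost everywhere, and satisfies $1/w_\rho\lesssim\prod_\alpha(1+|\ln|y_\alpha||)^2$. On compact subsets of $\R^4\setminus\{0\}$ the $u_\rho$ are bounded solutions of $\dv(w_\rho\nabla u_\rho)=0$. So they are equicontinuous, and $\int w_\rho|\nabla u_\rho|^2$ is bounded by Caccioppoli's inequality. Thus $(w_\rho-1)\nabla u_\rho\to0$ in $L^1_{\rm loc}$. Every limit of $u_\rho$ is therefore harmonic and bounded by $C|z|^{-2}$, so it equals $c|z|^{-2}$. If $\chi\in C_0^\infty$ equals $1$ near $0$, then $\int w_\rho\nabla u_\rho\cdot\nabla\chi=\int U\,d\mu$ for large $\rho$. In the limit, $4\pi^2c=\int U\,d\mu$.

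\emph{Step 3.} Let $T_Ru=\G(\one_{\{|z|>R\}}Wu)$. The norms of $T_R$ on $D$, on $L^\infty$ and on $\Gamma L^\infty$ are at most $CK_\infty(\one_{\{|z|>R\}}W)$, which tends to zero. For the last space, use $\Gamma(z)\lesssim\Gamma(q)$ when $|z|\ge|q|/2$, and \eqref{GG} otherwise.

Suppose that $u\in D$ and $(\cL+W)u=U$, with $U$ as in Step 2. Then
\[
u+T_Ru=\G(U-\one_{\{|z|\le R\}}Wu).
\]
The Neumann series shows that $|u|\lesssim\Gamma$. Step 2 applies to the right side for every $R$. Letting $R\to\infty$, we see that $u/\Gamma$ has a limit at infinity.

\emph{Step 4.} Let $a$ be critical and let $g>0$ span the kernel. For large $R$, the function $u=(1+T_R)^{-1}\G\one_{\{|q|<1\}}$ lies in $D$, satisfies $u\asymp\Gamma$, and solves $(\cL+W)u=0$ for $|q|>R$. Choose $\eps>0$ with $\eps u<g$ on $\{|q|\le R\}$. Then $(\eps u-g)_+\in D$ has zero energy and vanishes on this ball, so it vanishes identically. Hence the limit of $g/\Gamma$ is positive, and we normalize it to $1$.

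For the convergence in $H^1$, put $g_\rho=g(\rho\,\cdot)/\Gamma(\rho)$ and $e=g_\rho-|z|^{-2}$. Then
\[
\dv(w_\rho\nabla e)=\rho^2W(\rho\,\cdot)w_\rho g_\rho-\dv\big((w_\rho-1)\nabla|z|^{-2}\big).
\]
Test this equation with $\chi^2e$, where $\chi\in C_0^\infty(\R^4\setminus\{0\})$. On the support of $\chi$, the quantities $\sup|e|$, $\int\rho^2|W(\rho z)|\,dz$ and $\int(w_\rho-1)^2/w_\rho$ tend to zero. Hence $\int\chi^2w_\rho|\nabla e|^2\to0$. This proves (ii). Integration in polar coordinates gives (iii), because $\Phi^2$ has spherical mean $(1+o(1))|q|^{-4}(\ln|q|)^{-2k}$.

Let $a$ be subcritical. The function $u_1=(1+T_R)^{-1}1$ is bounded and tends to $1$ at infinity, by \eqref{GG} and Lemma \ref{lem:A}(iv). By coercivity there is $u\in D$ with $(\cL+W)u=-\one_{\{|q|\le R\}}Wu_1$. Then $g=u_1+u$ solves $(\cL+W)g=0$ and tends to $1$ by Step 3. Its negative part has compact support and zero energy, so it vanishes. Harnack's inequality gives $g>0$, which proves (i).

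\emph{Step 5.} Cover $\{|q|<r\}$ by a ball ($j=0$) and overlapping annuli on which $|q|\asymp2^j$. On the $j$th set $g$ is comparable to a constant, and $\int\Phi^2\asymp(1+j)^{-2k}$. Let $c_j$ be the $\mu$-mean of $v$ over this set, and $e_j$ the integral of $\Phi^2|\nabla v|^2$ over it. Poincar\'e's inequality gives
\[
\int_{j\text{th set}}\Phi^2|v-c_j|^2\lesssim4^je_j,\qquad|c_{j+1}-c_j|^2\lesssim4^j(1+j)^{2k}(e_j+e_{j+1}).
\]
Hence $2^{-j}(1+j)^{-k}|c_j-c_0|\lesssim\sum_{i\le j}2^{i-j}e_i^{1/2}$, and Young's inequality yields \eqref{H}. If $v=0$ for $|q|\ge r$, then \eqref{H} on the ball of radius $2r$ gives $\bar v^2\lesssim r^2\ell(r)^{2k}\int\Phi^2|\nabla v|^2$. This implies \eqref{D}.
\end{proof}

\section{The discrete spectrum of systems of four two-dimensional particles}\label{s:4}

\subsection{Statements of the results}
Let $\A$ be the set of critical triples and $\A_k=\{a\in\A:k_a=k\}$. The triples in $\A_0$ are called \emph{resonant}. If $a$ omits particle $i$ and $b$ omits particle $j\ne i$, put
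\[
\Lambda_{ab}=\frac{(m-m_i)(m-m_j)}{m\,(m-m_i-m_j)},\qquad\Lambda_{aa}=0 .
\]
We use the matrices
\[
\Lambda=(\Lambda_{ab})_{a,b\in\A},\qquad\Lambda_0=(\Lambda_{ab})_{a,b\in\A_0},\qquad B=\left(\frac{4\pi^2\Lambda_{ab}}{\|\Phi_a\|\,\|\Phi_b\|}\right)_{a,b\in\A_1}.
\]
For a symmetric matrix $Z$, $\tr Z_+^{1/2}$ is the sum of the square roots of its positive eigenvalues.

\begin{thm}\label{thm:main}
Assume \eqref{ass}. Let $N(E)$ be the number of eigenvalues of $H$ below $E<0$, and let $L=|\ln|E||$. As $E\to0$ the following holds.
\begin{enumerate}
\item[\textbf{(i)}] If $|\A_0|\ge2$, then $N(E)\sim\frac2\pi\tr(\Lambda_0)_+^{1/2}\,L^{1/2}$.
\item[\textbf{(ii)}] If $|\A_0|=1$ and $\A_1\ne\emptyset$, then $N(E)\asymp L^{1/4}$.
\item[\textbf{(iii)}] If $|\A_0|=1$ and $\A_1=\emptyset$, then the discrete spectrum of $H$ is finite.
\item[\textbf{(iv)}] If $\A_0=\emptyset$, then $N(E)=\frac1\pi\tr(B-\frac14)_+^{1/2}\ln L+o(\ln L)$. If moreover all eigenvalues of $B$ are less than $\frac14$, in particular if $|\A_1|\le1$, then the discrete spectrum is finite.
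\end{enumerate}
\end{thm}

\begin{cor}[Absence of the Efimov effect]\label{cor:abs}
If all pairs are subcritical, then the discrete spectrum of $H$ is finite. In particular, \cite[Theorem 5.1]{BBV} holds also for $d=2$, $N=4$.
\end{cor}

\begin{proof}
All $k_a$ equal $3$, so (iv) applies with $\A_1=\emptyset$. The hypotheses of \cite[Theorem 5.1]{BBV} are the following: $V_a=0$; the $V_\alpha\ne0$ are $\Delta$-bounded with relative bound zero and decay as in \eqref{ass}; $H_a\ge0$; and $H_a+\eps\Delta$ has essential spectrum $[0,\infty)$ for some $\eps>0$. They imply \eqref{ass}. By the HVZ theorem and Lemma \ref{lem:2}, they also imply that all pairs are subcritical.
\end{proof}

\begin{cor}[Identical particles]\label{cor:bos}
Suppose that the masses are equal and the interaction is invariant under permutations. Then $H$ has infinitely many negative eigenvalues if and only if both the pairs and the triples are critical. In that case
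\[
N(E)\sim\frac1\pi\Big(\frac{27}2\,|\ln|E||\Big)^{1/2}.
\]
The same statements hold on the bosonic subspace.
\end{cor}

\begin{thm}[The Efimov effect with pair forces only]\label{thm:ex}
There is a radial $V\in C_0^\infty(\R^2)$, $V\neq0$, such that four identical bosons interacting through the pair potential $V$ alone have essential spectrum $[0,\infty)$ and infinitely many negative eigenvalues.
\end{thm}

\begin{rem}
\textbf{(i)} Corollary \ref{cor:bos} with $V_\alpha=0$ proves the law predicted in \cite{Ni}, for bounded three-body potentials. Theorem \ref{thm:main}(i) also reproduces the mass-dependent constants in \cite[(18), (34)]{Ho}.

\textbf{(ii)} Theorem \ref{thm:main} leaves finiteness undecided only when $\A_0=\emptyset$ and the largest eigenvalue of $B$ is exactly $\frac14$. We do not determine the constant in case (ii). We make no claim about dropping the hypothesis on small clusters for particles on the line, or for more than four particles.
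\end{rem}

\subsection{Proof of Theorem \ref{thm:main} -- Auxiliary results}
Write $t=\ln|x|$, $R=e^n$, $S_n=\{e^n<|x|<e^{n+1}\}$ and $S=S_0$. Let $\mathcal K_a(\kappa)=\{|q_a|\le\kappa|\xi_a|\}$. Fix $\kappa$ so small that, apart from the origin, the cones $\mathcal K_a(2\kappa)$ are disjoint and do not meet $\{y_\alpha=0\}$ for $\alpha\not\subset a$. On $\mathcal K_a(2\kappa)$ we then have
\begin{equation}\label{I}
H=H_a-\Delta_{\xi_a}+O(|x|^{-2-\nu}).
\end{equation}
Choose functions $\chi_a$, one for each triple, and $\chi_0$. They are smooth off the origin and homogeneous of degree zero, with $\sum_j\chi_j^2=1$, $\chi_a=1$ on $\mathcal K_a(\kappa)$, and $\chi_a=0$ outside $\mathcal K_a(2\kappa)$. To each index $j$ we attach the following data.
\[
\begin{array}{l|cccc}
j&\Theta_j&\theta_j&U_j=-\Delta\theta_j/\theta_j&\sigma_j\\ \hline
a\text{ critical}&\Phi_a&|q_a|^{-2}&0&k_a\\
a\text{ subcritical}&\Phi_a|\xi_a|^{-2}&|\xi_a|^{-2}&-4|\xi_a|^{-2}&-k_a\\
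0&J|x|^{-2}&|x|^{-2}&4|x|^{-2}&-s
\end{array}
\]
By Lemma \ref{lem:2} and Theorem \ref{thm:3}, the functions $\Theta_j^n(z)=R^2n^{\sigma_j}\Theta_j(Rz)$ converge to $\theta_j$ almost everywhere on $S\cap\operatorname{supp}\chi_j$. Away from the planes $\Pi_a$, $a\in\A$, they are bounded there, and their reciprocals are bounded in every $L^p$, $p<\infty$.

Put $U=\sum_j(\chi_j^2U_j-|\nabla\chi_j|^2)$ and $\Omega=X\setminus\bigcup_{a\in\A}\mathcal K_a(\kappa)$. Then $|U|\lesssim|x|^{-2}\one_\Omega$. The limit problem is given by the form
\[
\fq[\varphi]=\sum_j\int_S\theta_j^2|\nabla(\chi_j\varphi/\theta_j)|^2+\int_SU\varphi^2 .
\]
For $F\in\R^{\A}$ let $\varphi_F=\sum_{a\in\A}F_a\theta_a$.

\begin{lem}[The limit problem]\label{lem:lim}
Suppose that the integrals in $\fq[\varphi]$ are finite, and that for each $a\in\A$ the function $|q_a|^{-6}|\varphi/\theta_a-F_a|^2$ is integrable near every point of $\Pi_a\cap S$. Then $r=\varphi-\varphi_F$ satisfies
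\[
\fq[\varphi]=-8\pi^3\br{\Lambda F,F}+\fq[r],\qquad\fq[r]\ge4\int_S|z|^{-2}r^2 .
\]
\end{lem}

\begin{proof}
We have $X=\R^3\otimes\R^2$. If $a$ omits $i$, then $\Pi_a=e_a\otimes\R^2$, where $e_a$ is proportional to $(\delta_{il}-m_i/m)_l$. If $b$ omits $j$, the squared cosine of the angle between $e_a$ and $e_b$ is $m_im_j/((m-m_i)(m-m_j))$. Hence
\begin{equation}\label{ang}
|q_b|^{-2}=\Lambda_{ab}|\xi_a|^{-2}\quad\text{on }\Pi_a .
\end{equation}
Let $\phi$ be homogeneous of degree $-2$ and smooth off the planes, and put $v_j=\chi_j\phi/\theta_j$. The integrand of $\fq[\phi]$ equals
\begin{equation}\label{div}
\phi\,(-\Delta\phi)+\dv\sum_j\theta_j^2v_j\nabla v_j ,
\end{equation}
and the vector field has no flux through $\partial S$. The function $\phi=\varphi_F$ is harmonic, and near $\Pi_a$ we have $v_a=F_a+|q_a|^2\sum_{b\ne a}F_b\theta_b$. The flux into a thin tube around $\Pi_a$ therefore tends to
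\[
-4\pi^2F_a\sum_{b\neq a}F_b\int_{\Pi_a\cap S}\theta_b=-8\pi^3F_a\sum_b\Lambda_{ab}F_b .
\]
So $\fq[\varphi_F]=-8\pi^3\br{\Lambda F,F}$.

Suppose first that $r$ vanishes near the planes $\Pi_a$, $a\in\A$. The ratios $\theta_j/\theta_0$ have zero normal derivative on $\partial S$. So the ground state representation and the IMS formula produce no boundary terms, and give
\[
\fq[r]=\int_S\theta_0^2|\nabla(r/\theta_0)|^2+4\int_S|z|^{-2}r^2,\qquad\fq[\varphi_F,r]=\int_S(-\Delta\varphi_F)\,r=0 .
\]
In general, apply the inequality $\int\tau^{-3}|v-v(0)|^2d\tau\lesssim\int\tau^{-1}|v'|^2d\tau$ to $v=\varphi/\theta_a$ in the variable $\tau=|q_a|/|\xi_a|$. Here $|z|$ and the directions of $q_a$ and $\xi_a$ are kept fixed. The hypothesis forces $v(0)=F_a$ almost everywhere. Hence $|q_a|^{-6}(r/\theta_a)^2$ is integrable on all of $S\cap\mathcal K_a(\kappa)$. Cutting $r$ off in shrinking cones around the planes then approximates it in the form norm, and the lemma follows.
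\end{proof}

The next lemma is the localization of \cite[Appendix C]{BBV}. Put $\tilde Q[\psi]=Q[\psi]-\||x|^{-2}\psi\|^2$.

\begin{lem}\label{lem:ext}
For every $t_0$ there is $C$ such that $N(E)\le C+\tilde N(E)$ for all $E<0$. Here $\tilde N(E)$ is the largest dimension of a space of functions vanishing for $t\le t_0+1$ on which $\tilde Q[\psi]+|E|\|\psi\|^2$ is negative definite.
\end{lem}

\begin{proof}
Let $\vartheta(|x|)$ be a $C^1$ function that increases strictly from $0$ to $\pi/2$ on $\{t_0+1\le t\le t_0+2\}$ and is constant on either side. Then $\vartheta'^2\le C\cos^2\vartheta+|x|^{-4}\sin^2\vartheta$, because $\vartheta'$ vanishes at the outer end. By the IMS formula,
\[
Q[\psi]\ge Q[\psi\cos\vartheta]-C\|\psi\cos\vartheta\|^2+\tilde Q[\psi\sin\vartheta].
\]
The first two terms form a Dirichlet problem on a ball. Their sum is nonnegative on a subspace of finite codimension.
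\end{proof}

\subsection{Reduction to ordinary differential operators}
For $a\in\A$ put $M_a(t)=2\pi^2t$ if $k_a=0$, and $M_a(t)=\|\Phi_a\|^2$ otherwise. For $h=(h_a(t))_{a\in\A}$ put $F_a=t^{-k_a}h_a$ and
\[
\mathcal E_\eps[h]=\int\Big((1-\eps)\sum_aM_a|h_a'|^2-4\pi^2\br{\Lambda F,F}-\eps|F|^2\Big)dt .
\]
The \emph{index} of a form is the largest dimension of a subspace on which it is negative definite.

\begin{prop}\label{prop:red}
Let $\eps>0$ be small, and let $t_0$ be a sufficiently large integer. There is $C$ such that the following holds for small $|E|$.
\begin{enumerate}
\item[\textbf{(i)}] $N(E)$ is at least the index of $\mathcal E_{-\eps}$ on $H_0^1(t_0,\frac L2-4\ln L)$.
\item[\textbf{(ii)}] $N(E)$ is at most $C+C|\A_0|L^{1/3}$ plus the index of $\mathcal E_\eps$ on $\{h\in H^1(t_0,T):h(t_0)=0\}$, where $T$ is an integer with $|T-\frac L2|\le C$.
\end{enumerate}
\end{prop}

It suffices to prove this with $\eps$ replaced by a fixed multiple of $\eps$.

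\begin{proof}[Proof of Proposition \ref{prop:red}(i)]
For $a\in\A$ let $\zeta_a$ be a smooth cutoff of degree zero, equal to $1$ on $\mathcal K_a(\kappa_1)$ and to $0$ outside $\mathcal K_a(2\kappa_1)$, with $|\nabla\zeta_a|\lesssim|q_a|^{-1}$. Put $\zeta_0=1-\sum\zeta_a$ and $\phi_F=\sum\zeta_aF_a\theta_a+\zeta_0\varphi_F$. The difference $r=\phi_F-\varphi_F=-\sum_a\zeta_a\sum_{b\ne a}F_b\theta_b$ has $\fq[r]\lesssim\kappa_1^2|F|^2$. By \eqref{div} and Lemma \ref{lem:lim} we can fix $\kappa_1<\kappa/2$ such that
\begin{equation}\label{mod}
\int_S\phi_F(-\Delta\phi_F)=\fq[\phi_F]\le-8\pi^3\br{\Lambda F,F}+\eps|F|^2 .
\end{equation}
The Laplacian is taken off the planes. Our trial function is
\begin{equation}\label{trial}
\psi=\sum_{a\in\A}\zeta_a\,h_a(t)\,\Phi_a+\zeta_0\,J\,t^{-s}\varphi_{F(t)} .
\end{equation}
Take cutoffs $\eta_a$ of degree zero, equal to $1$ near $\Pi_a$ and supported in the interior of $\mathcal K_a(\kappa_1)$. Put $\eta_0=1-\sum\eta_a$, so that $Q[\psi]=\sum_jQ[\psi,\eta_j\psi]$.

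On the support of $\eta_a$ we have $\psi=h_a(t)\Phi_a$, and $\nabla\eta_a\perp\nabla t$. For fixed $q_a$, integration of a function of $t$ against $|x|^{-2}d\xi_a$ is integration against $2\pi\,dt$ over $t>\ln|q_a|$. So \eqref{I} and Theorem \ref{thm:3}(iii) give, for large $t_0$,
\[
Q[\psi,\eta_a\psi]\le2\pi(1+\eps)\int M_a|h_a'|^2dt+\eps\int F_a^2\,dt .
\]
With $u=\psi/J$, the remaining term is
\[
Q[\psi,\eta_0\psi]=\int J^2\big(\nabla u\cdot\nabla(\eta_0u)+W\eta_0u^2\big).
\]
Consider the part of this integral over $S_n$, first with $F$ frozen at the value $F(n)$. On $S\cap\operatorname{supp}\eta_0$, the weight $n^{-2s}J(Rz)^2$ is bounded and tends to $1$ almost everywhere. By Theorem \ref{thm:3}(ii), $R^2n^su(Rz)$ is bounded and approaches $\phi_F$ in $H^1$ with this weight. By Lemma \ref{lem:A}(iv), the term with $W$ is $O(n^{-2})|F|^2$. So this part equals
\[
\int_S\nabla\phi_F\cdot\nabla(\eta_0\phi_F)+o(1)|F|^2=\int_S\phi_F(-\Delta\phi_F)+o(1)|F|^2 .
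\]
The boundary terms on the two spheres cancel by homogeneity.

Unfreezing $F$ changes the result by at most $\int_n^{n+1}(\eps|F|^2+C_\eps|F'|^2)\,dt$. Moreover $|F_a'|^2\lesssim t^{-2k_a}|h_a'|^2+t^{-2}F_a^2$ and $t^{-2k_a}=o(M_a)$. With \eqref{mod} we obtain $Q[\psi]\le2\pi\mathcal E_{-C\eps}[h]$ for large $t_0$. Finally $\|\psi\|^2\lesssim\int e^{2t}t^6|F|^2dt$. On the given interval this yields $|E|\|\psi\|^2\le\eps\int|F|^2$. The min-max principle proves (i).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:red}(ii)]
We estimate $\tilde N(E)$. Let $\psi=0$ for $t\le t_0+1$, and put $v_j=\chi_j\psi/\Theta_j$. The IMS formula and \eqref{gsr} give
\[
\tilde Q[\psi]=\sum_j\int\Theta_j^2|\nabla v_j|^2+\int U\psi^2+\sum_j\int Y_j\Theta_j^2v_j^2 .
\]
Here $Y_a=O(|x|^{-2-\nu})$ by \eqref{I}, and $Y_0=W+4|x|^{-2}\sum_\alpha x\cdot\dr_\alpha-|x|^{-4}$. On the support of $\chi_0$, one of any two overlapping pairs has $|y_\alpha|\gtrsim|x|$. So \eqref{Wb} gives $|Y_0|\lesssim|x|^{-1}\sum_\alpha\omega(y_\alpha)$ there.

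We estimate the term with $Y_0$ by Lemma \ref{lem:A}(iii),(iv) and a partition of unity in $t$. For $a\in\A$ we estimate the term with $Y_a$ by \eqref{D} at fixed $\xi_a$. This gives
\begin{equation}\label{sh}
\tilde Q[\psi]\ge\sum_{n\ge t_0}\int_{S_n}\Big(\big(1-\tfrac Cn\big)\sum_j\Theta_j^2|\nabla v_j|^2+U\psi^2-\tfrac Cn\one_\Omega|x|^{-2}\psi^2\Big).
\end{equation}

Let $a\in\A$ and $A_n=\{e^n<|\xi_a|<e^{n+1}\}\subset\R^2$. Over $A_n$ consider the tube $\{|q_a|<\rho\}$. If $k_a\ge1$, the radius $\rho$ is a large constant. If $k_a=0$, we take $\rho=\exp(i^3-i)$ for $i^3\le n<(i+1)^3$. In both cases $\rho/R\to0$, and we can arrange that
\[
\tilde M_a:=\int_{|q_a|<\rho}\Phi_a^2\ge(1-\eps)M_a(t)\qquad\text{for }n\le t\le n+1,\ n\ge t_0 .
\]
Put $\tilde h_a(\xi_a)=\tilde M_a^{-1}\int_{|q_a|<\rho}\Phi_a^2v_a\,dq_a$, and let $h_a(t)$ be its mean over the circle $|\xi_a|=e^t$. Then $h(t_0)=0$. Only the resonant components can jump, and only at cubes of integers. By the Cauchy--Schwarz inequality,
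\[
\int_{A_n}\int_{|q_a|<\rho}\Phi_a^2|\nabla_{\xi_a}v_a|^2\ge I_{a,n}:=\tilde M_a\int_{A_n}|\nabla\tilde h_a|^2\ge2\pi(1-\eps)\int_n^{n+1}M_a|h_a'|^2dt .
\]
Let $\fq_n[\psi]$ be the $n$th term of \eqref{sh} with the $\xi_a$-derivatives of $v_a$ omitted inside the tubes. Then
\begin{equation}\label{sh2}
\tilde Q[\psi]\ge\sum_{n\ge t_0}\Big(\fq_n[\psi]+(1-\eps)\sum_aI_{a,n}\Big).
\end{equation}

\begin{lem}\label{lem:shell}
For all sufficiently large $n$ and all $\psi$,
\[
\fq_n[\psi]+\eps\sum_aI_{a,n}\ge-2\pi\int_n^{n+1}\big(4\pi^2\br{\Lambda F,F}+\eps|F|^2\big)\,dt .
\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:shell}]
Suppose that the inequality fails for functions $\psi_n$ along a sequence $n\to\infty$. We pass to subsequences freely. Put $\varphi_n(z)=R^2\psi_n(Rz)$ and $v_j^n=\chi_j\varphi_n/\Theta_j^n$. Normalize so that
\begin{equation}\label{norm}
\int_{S\cap\Omega}\varphi_n^2+\int_n^{n+1}|F|^2dt=1 .
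\end{equation}
This is possible, since the inequality is trivial when the left side of \eqref{norm} vanishes. The gradient terms of $\fq_n$ and the numbers $I_{a,n}$ are then bounded. Since $\tilde M_an^{2k_a}\to\infty$, Poincar\'e's inequality on $A_0$ shows that $n^{-k_a}\tilde h_a(R\,\cdot)$ converges in $L^2(A_0)$ to a constant $F_a^\infty$. Likewise $F(n+\cdot)\to F^\infty$ in $L^2(0,1)$.

For $0<\tau<\kappa$ let $S^\tau=S\setminus\bigcup_{a\in\A}\mathcal K_a(\tau)$. For large $n$ this set does not meet the rescaled tubes. By H\"older's inequality and the bounds on $1/\Theta_j^n$, the $v_j^n$ are bounded in $L^p(S\cap\Omega)$, and their gradients are bounded in $L^p(S^\tau)$, for every $p<2$. So they are bounded in $W^{1,p}(S^\tau)$, which embeds compactly in $L^2$ for $p>3/2$. Thus $\varphi_n=\sum_j\chi_j\Theta_j^nv_j^n$ converges in every $L^2(S^\tau)$ to a function $\varphi$, and $\Theta_j^n\nabla v_j^n$ converges weakly to $\theta_j\nabla(\chi_j\varphi/\theta_j)$. Therefore $\fq[\varphi]\le\liminf\fq_n[\psi_n]$, and
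\begin{equation}\label{fail}
\fq[\varphi]\le-8\pi^3\br{\Lambda F^\infty,F^\infty}-2\pi\eps|F^\infty|^2 .
\end{equation}

It remains to check the hypothesis of Lemma \ref{lem:lim}. Let $a\in\A$ and $0<\tau<\tau'$. At fixed $\xi_a$, \eqref{H} gives $|\tilde h_a-\bar v_a|^2\lesssim\rho^2\int_{|q_a|<\rho}\Phi_a^2|\nabla_{q_a}v_a|^2$. A second application of \eqref{H} gives
\[
\int_{\tau R<|q_a|<\tau'R}|q_a|^{-2}\Phi_a^2|v_a-\tilde h_a|^2\lesssim\Big(1+\frac{\rho^2}{\tau^2R^2}\Big)\int_{|q_a|<\tau'R}\Phi_a^2|\nabla_{q_a}v_a|^2 .
\]
Integrate over $\xi_a\in RA'$, where $A'\subset A_0$ is compact. Choose $\tau'$ so small that the resulting cylinder lies in $S_n\cap\mathcal K_a(\kappa)$. Rescale, let $n\to\infty$, and then let $\tau\to0$. By Fatou's lemma, $|q_a|^{-6}|\varphi/\theta_a-F_a^\infty|^2$ is integrable over $\{|q_a|<\tau'\}\times A'$.

Lemma \ref{lem:lim} and \eqref{fail} now give $F^\infty=0$ and $\varphi=0$. This contradicts \eqref{norm}.
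\end{proof}

We apply Lemma \ref{lem:shell} to the terms of \eqref{sh2} with $n<T$. For $n\ge T$ we use
\[
\fq_n[\psi]\ge-C\int_{S_n}|x|^{-2}\psi^2\ge-|E|\int_{S_n}\psi^2 ,
\]
which holds for a suitable integer $T=\frac L2+O(1)$. Thus $\tilde Q[\psi]+|E|\|\psi\|^2\ge2\pi\mathcal E_{3\eps}[h]$, where the integral runs over $(t_0,T)$ and ignores the jumps. The map $\psi\mapsto h$ is linear, and at most $|\A_0|T^{1/3}$ linear conditions remove the jumps. Lemma \ref{lem:ext} completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(i), (iv) and of Corollary \ref{cor:bos}}
We use two facts from Sturm's oscillation theory. They hold on $(t_0,T)$ with a Dirichlet condition at $t_0$ and either boundary condition at $T$.
\begin{itemize}
\item The form $\int(t\,y'^2-\lambda y^2)\,dt$ has index $\frac2\pi(\lambda_+T)^{1/2}+o(T^{1/2})$.
\item The form $\int(y'^2-\lambda t^{-2}y^2)\,dt$ has index $\frac1\pi(\lambda-\frac14)_+^{1/2}\ln T+O(1)$. It is nonnegative for $\lambda\le\frac14$.
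\end{itemize}
Let $k$ be the smallest value of $k_a$ on $\A$. For lower bounds we set the components with $k_a>k$ equal to zero. For upper bounds we decouple them by $|F_aF_b|\le\eps F_a^2+\eps^{-1}F_b^2$. A decoupled component with $k_a=1$ has index $O(\ln T)$. One with $k_a\ge2$ is nonnegative for large $t_0$, by Hardy's inequality.

In case (i), the resonant components give the form $2\pi^2\int(t|h'|^2-2\br{\Lambda_0h,h})\,dt$, up to changes of order $\eps$ in the coefficients. Diagonalize $\Lambda_0$, use $T\sim L/2$, and let $\eps\to0$. This proves (i).

In case (iv), the components $y_a=\|\Phi_a\|h_a$, $a\in\A_1$, give in the same sense the form $\int(|y'|^2-t^{-2}\br{By,y})\,dt$. This yields the asymptotic formula. If $B<\frac14$, then $\mathcal E_\eps\ge0$ for small $\eps$ and large $t_0$, so $N(E)$ is bounded. This proves (iv).

For identical particles, either $\A_0=\A_1=\emptyset$ or all four triples are resonant. In the second case $\Lambda_{ab}=\frac98$ for $a\neq b$. The only positive eigenvalue of $\Lambda_0$ is then $\frac{27}8$, with a constant eigenvector. Choose $f_\alpha$ even and the $\zeta_a$ symmetric. The $\Phi_a$ are symmetric by Step 1 of the proof of Theorem \ref{thm:3}. So \eqref{trial} with equal components $h_a$ is a bosonic function, and the lower bound holds on the bosonic subspace. The upper bound holds there a fortiori. This proves Corollary \ref{cor:bos}.\qed

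\section{Systems with exactly one resonant triple}\label{s:one}

We now prove Theorem \ref{thm:main}(ii) and (iii). Here the error $\eps|F|^2$ in Proposition \ref{prop:red} is too large for the resonant component, so we treat that component separately. Let $\A_0=\{a\}$, $\Phi=\Phi_a$, $g=g_a$ and $q=q_a$. Then $J_a\asymp1$ and $\Phi\asymp\br q^{-2}$. We keep the cutoffs $\zeta_b$, $b\in\A$, and write $\zeta=\zeta_a$.

\begin{lem}\label{lem:mor}
There is $\gamma>0$ such that $\fint_{B_r}|\nabla\ln g|\lesssim r^{-1}(r/R)^\gamma$ for all balls $B_r$ contained in a region $\{|q|\asymp R\}$, with $R$ large.
\end{lem}

\begin{proof}
We may assume that $r/R$ is small. On the concentric ball of radius $r'=(rR)^{1/2}$ we have $g\asymp R^{-2}$ and $|W_a|\lesssim R^{-1}\sum\omega(y_\alpha)$. So on this ball $g$ is the sum of a solution of $\dv(J_a^2\nabla u)=0$ and a Green potential of size $O(r'/R)R^{-2}$. The H\"older estimate for $u$ shows that the oscillation of $g$ on $B_{2r}$ is $O((r/R)^\gamma)R^{-2}$, for some $\gamma\in(0,\frac12]$. Since $r^2\fint_{B_{2r}}|W_a|\lesssim r/R$, Caccioppoli's inequality gives the claim.
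\end{proof}

\subsection{The lower bound in case (ii)}
Put $\Psi=\Phi\,(\zeta+(1-\zeta)J^at^{-s})$. We first show that
\begin{equation}\label{diag}
\int_{S_n}|\Psi H\Psi|\lesssim n^{-1}.
\end{equation}
Where $\zeta=1$, this follows from \eqref{I} and $\int_{S_n}\Psi^2\lesssim nR^2$. Elsewhere $\Psi\lesssim R^{-2}$, so it suffices to bound the mean of $|H\Psi/\Psi|$ by $CR^{-2}n^{-1}$.

Where $0<\zeta<1$, the function $J^at^{-s}-1$, its gradient and its Laplacian are $O(n^{-1})$, $O(R^{-1}n^{-1})$ and $O(R^{-2}n^{-1})$, respectively. Hence $|H\Psi/\Psi|\lesssim(nR)^{-1}(|\nabla\ln\Phi|+R^{-1})$ there. Where $\zeta=0$,
\begin{equation}\label{HP}
\frac{H\Psi}\Psi=\sum_{b\ne a}W_b-2\sum_{\alpha\not\subset a}\dr_\alpha\cdot\nabla\ln g+O\Big(\frac{|\nabla\ln(Jg)|+R^{-1}}{nR}\Big).
\end{equation}
Lemma \ref{lem:mor} and Lemma \ref{lem:A}(iv) give the required bound in both regions. For the second sum in \eqref{HP} we use Fubini's theorem in the coordinates $(q,y_\alpha)$. This proves \eqref{diag}.

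Let $b\in\A_1$. Fix $u_0\in C_0^\infty(0,1)$, $u_0\ne0$, and put $u(t)=u_0((t-t_1)/l)$, where $l\geq1$ and $[t_1,t_1+l]\subset[T,2T]$. Consider
\[
\psi_1=T^{-1/2}u(t)\Psi,\qquad\psi_2=u(\ln|\xi_b|)\,\zeta_b\Phi_b .
\]
By \eqref{gsr}, \eqref{I}, \eqref{diag} and Theorem \ref{thm:3},
\[
Q[\psi_1]+Q[\psi_2]\lesssim l^{-1}+lT^{-2}.
\]
Next,
\[
H\psi_2=-u\,(\Phi_b\Delta\zeta_b+2\nabla\Phi_b\cdot\nabla\zeta_b)+O\big((l^{-1}+|x|^{-\nu})|x|^{-2}\Phi_b\big),
\]
with the last term supported in $\mathcal K_b(2\kappa_1)$. The integral of $|x|^{-2}\Phi_b\Psi$ over $S_n\cap\mathcal K_b(2\kappa_1)$ is $O(n^{-1})$.

On the support of $\nabla\zeta_b$ in $S$, the functions $\Theta_b^n$ converge to $\theta_b$ in $W^{1,1}$, and $R^2\Psi(Rz)$ converges boundedly to $\theta_a$ almost everywhere. Hence
\[
-n\int_{S_n}\Psi\,(\Phi_b\Delta\zeta_b+2\nabla\Phi_b\cdot\nabla\zeta_b)\to\int_{S\setminus\Pi_b}\theta_a\big(-\Delta(\zeta_b\theta_b)\big)=-4\pi^2\int_{\Pi_b\cap S}\theta_a=-8\pi^3\Lambda_{ab},
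\]
by Green's formula and \eqref{ang}. So $Q[\psi_1,\psi_2]\le-clT^{-3/2}$ for large $l$ and $T$.

Take $l=C_1T^{3/4}$ with $C_1$ large. Then $Q[\psi_1+\psi_2]\le-T^{-3/4}$. For $T=L/5$, the term $|E|\|\psi_1+\psi_2\|^2$ is exponentially small in $T$. There are $\gtrsim T^{1/4}$ such functions with disjoint supports. Hence $N(E)\gtrsim L^{1/4}$.

\subsection{The upper bounds in cases (ii) and (iii)}
Let $p=\frac14$ in case (ii) and $p=\frac34$ in case (iii). We estimate $\tilde N(E)$, choosing first a large constant $C_2$ and then a large integer $t_0$. For each triple $b\ne a$ take a cutoff $\hat\chi_b$ that depends on $\ln(t^p|q_b|/|x|)/\ln C_2$. It equals $1$ for $|q_b|\le t^{-p}|x|$ and $0$ for $|q_b|\ge C_2t^{-p}|x|$. Complete these cutoffs by $\hat\chi_0$ to a quadratic partition of unity, and put $\psi_j=\hat\chi_j\psi$. The localization error is at most $\sum_b\int Z_b(\psi_b^2+\psi_0^2)$, where
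\[
Z_b=C(\ln C_2)^{-2}|q_b|^{-2}\,\one_{\{t^{-p}|x|\le|q_b|\le C_2t^{-p}|x|\}} .
\]
For $t\ge L$ we have $Z_b\le|E|$, so this part of the error is absorbed by $|E|\|\psi\|^2$. It remains to bound the indices of the forms in $\psi_b$ and $\psi_0$, with $Z_b$ restricted to $t<L$.

\emph{The forms in $\psi_b$.} Write $\psi_b=\Phi_bw$ and use \eqref{gsr} and \eqref{I}. Suppose that $b$ is subcritical. Then $\Phi_b\asymp J_b$. For fixed $\xi_b$, the norm $K_\infty$ of $Z_b$ on $\R^4$ is $O(1/\ln C_2)$, and that of the error in \eqref{I} is $O(|\xi_b|^{-\nu})$. So the form is nonnegative by Lemma \ref{lem:A}(iii).

Suppose that $b$ is critical. By \eqref{H} and \eqref{D}, the form is bounded below by
\[
c\int|\nabla\bar w|^2d\xi_b-C\int_{\ln|\xi_b|<L}(\ln|\xi_b|)^{2p-2k_b}|\xi_b|^{-2}\bar w^2\,d\xi_b .
\]
Here $\bar w=0$ for $\ln|\xi_b|\le t_0$. The nonradial modes are nonnegative, and the radial mode gives $\int(c\,y'^2-Ct^{2p-2k_b}y^2)\,dt$. If $k_b\ge2$, this is nonnegative by Hardy's inequality. If $k_b=1$, then $p=\frac14$, and its index is $O(L^{1/4})$.

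\emph{The form in $\psi_0$.} For each subcritical pair, replace $V_\alpha$ by $V_\alpha-\lambda\one_{\{|y|<1\}}$, with the largest $\lambda$ that keeps $h_\alpha$ nonnegative. By the proof of Lemma \ref{lem:2}, the new pair is critical. The replacement lowers $H$ and does not change $H_a$. Define $\Psi$ as before, but for the new potentials. Then $s=0$ and $\Psi\asymp\br q^{-2}$. With $v=\psi_0/\Psi$,
\[
\tilde Q[\psi_0]\ge\int\Psi^2(|\nabla v|^2+Yv^2),
\]
where $Y+|x|^{-4}$ is the ratio $H\Psi/\Psi$ for the new operator. On $\mathcal K_a(\kappa_1)$ we have $Y=O(|x|^{-2-\nu})$. Put $\omega_1(y)=\br y^{-1-\delta}+\sum|\dr_\alpha(y)|$, with the new $\dr_\alpha$. On the rest of the support of $\psi_0$ we have $|q_b|\ge|x|/t$ for $b\neq a$, and the computation that gave \eqref{HP} yields
\[
|Y|\lesssim t^3|x|^{-2-\delta}+\frac t{|x|}\sum_\alpha\omega_1(y_\alpha)+\sum_{\alpha\not\subset a}\omega_1(y_\alpha)|\nabla\ln g| .
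\]
We have $\|e^{\sigma\Delta}\omega_1\|_\infty\lesssim\min\{\sigma^{-1/4},\sigma^{-(1+\delta)/2}\}$. For the last sum we also use Lemma \ref{lem:mor} and the coordinates $(q,y_\alpha)$. It follows that the right side, restricted to $S_n\setminus\mathcal K_a(\kappa_1)$, has norm $K_R$ at most $CR^{-\delta'}$ for some $\delta'>0$. By Lemma \ref{lem:A}(iii) with weight $1$,
\begin{equation}\label{Y}
\int|Y|\Psi^2v^2\lesssim\sum_nR^{-\delta'}\int_{S_n}\Psi^2(|\nabla v|^2+R^{-2}v^2).
\end{equation}

Let $v_n$ be the mean of $v$ over $S_n$ with weight $\br q^{-4}$, and let $e_n=\int_{|t-n|<5}\Psi^2|\nabla v|^2$. By \eqref{H}, this weight satisfies Poincar\'e's inequality on $\{|q|<r\}$ with constant $Cr^2$. Combine this with the usual Poincar\'e inequality on an annulus in $\xi_a$, and with the usual one away from $\Pi_a$. This gives
\[
R^{-2}\int_{|t-n|<2}\Psi^2|v-v_n|^2\lesssim e_n .
\]
Since $R^{-2}\int_{S_n}\Psi^2\asymp n$, we get $n|v_{n+1}-v_n|^2\lesssim e_n$. Hardy's inequality in $q_b\in\R^4$, applied to a cutoff of $v-v_n$, gives
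\[
\int_{S_n}Z_b\Psi^2v^2\le C(\ln C_2)^{-2}e_n+C'n^{-2p}v_n^2 ,
\]
where only $C'$ depends on $C_2$. Together with \eqref{Y}, the form in $\psi_0$ is therefore bounded below by
\[
c\sum_nn|v_{n+1}-v_n|^2-C\sum_{n\le L}n^{-2p}v_n^2-C\sum_nne^{-\delta'n}v_n^2,\qquad v_n=0\text{ for }n\le t_0 .
\]
Interpolate the $v_n$ linearly, and use Hardy's inequality $\int t\,y'^2\ge\frac14\int t^{-1}(\ln t)^{-2}y^2$. It absorbs the last sum. For $p=\frac34$ it also absorbs the second sum, so the form is nonnegative. For $p=\frac14$ the index is at most that of $\int_{t_0}^{L+1}(t\,y'^2-Ct^{-1/2}y^2)\,dt$, which is $O(L^{1/4})$.

Adding the indices and using Lemma \ref{lem:ext} completes the proof of Theorem \ref{thm:main}.\qed

\section{The Efimov effect in a system with pair interactions only}\label{s:ex}

\begin{proof}[Proof of Theorem \ref{thm:ex}]
Take unit masses. In the variable $x_i-x_j$ the pair Hamiltonian is $-2\Delta+V$. Fix a radial $\phi\in C_0^\infty(\R^2)$ with $\phi(y)=-|y|^2$ near the origin. For $\lambda\ge0$ put
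\[
f_\lambda=e^{\lambda\phi},\qquad V_\lambda=2\Delta f_\lambda/f_\lambda=2\lambda\Delta\phi+2\lambda^2|\nabla\phi|^2 .
\]
The solution $f_\lambda$ is positive and bounded, so the pair Hamiltonian is nonnegative and critical for every $\lambda$. By \eqref{W}, the three-particle form at $J_\lambda u$ is $Q_\lambda[u]=\int J_\lambda^2(|\nabla u|^2+W_\lambda u^2)$, where
\[
J_\lambda=\prod_{i<j}f_\lambda(x_i-x_j),\qquad W_\lambda=-2\lambda^2\sum_{i=1}^3\nabla\phi(x_i-x_j)\cdot\nabla\phi(x_i-x_k),\qquad\{i,j,k\}=\{1,2,3\}.
\]
The function $J_\lambda$ is bounded above and below, and $W_\lambda$ is supported in a fixed compact subset of $\R^4$. So $Q_\lambda$ is a norm-continuous family of bounded forms on $\dot H^1(\R^4)$. The form $Q_0$ is coercive.

Near $q=0$ we have $J_\lambda^2=e^{-6\lambda|q|^2}$ and $W_\lambda=-12\lambda^2|q|^2$. Fix a cutoff $u$ that is supported in this neighbourhood and equals $1$ near $0$. As $\lambda\to\infty$, the gradient term of $Q_\lambda[u]$ is exponentially small, while the potential term is at most $-c/\lambda$. So $Q_\lambda[u]<0$ for large $\lambda$.

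Let $\lambda_*\in(0,\infty)$ be the smallest $\lambda$ for which $Q_\lambda$ is not coercive. By continuity, $Q_{\lambda_*}\ge0$. Thus $V=V_{\lambda_*}$ satisfies \eqref{ass}. By Step 1 of the proof of Theorem \ref{thm:3}, the triples are critical. Corollary \ref{cor:bos} gives the result.
\end{proof}

\appendix
\section{Properties of the weights}\label{app}

Let $d\in\{4,6\}$, and let $P$ be a product, possibly empty, of functions $f_\alpha(y_\alpha)$ on $\R^d$. Put $d\mu=P^2dx$ and $\cL=-P^{-2}\dv P^2\nabla$. Let $\G(x,z)$ be the Green function of $\cL$ with respect to $\mu$. For $R\in(0,\infty]$ define
\[
K_R(U)=\sup_x\int_0^{R^2}(e^{\sigma\Delta}|U|)(x)\,d\sigma .
\]
In particular, $K_\infty(U)$ is a constant multiple of $\sup_x\int|x-z|^{2-d}|U(z)|\,dz$.

We use the following published results on Muckenhoupt $A_2$ weights. The measure $\mu$ of such a weight is doubling. It satisfies the scale-invariant $L^2$ Poincar\'e inequality on balls and on annuli of fixed shape \cite{FKS,Ch}. Solutions of $\cL u=0$ satisfy scale-invariant Harnack and H\"older estimates \cite{FKS}. Doubling and the Poincar\'e inequality imply that the heat kernel of $\cL$ has upper and lower bounds of the form $C\mu(B(z,\sqrt\sigma))^{-1}e^{-c|x-z|^2/\sigma}$ \cite{St}.

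\begin{lem}\label{lem:A}
\begin{enumerate}
\item[\textbf{(i)}] $P^2$ is an $A_2$ weight, and $\mu(B(z,r))\asymp r^d\prod\ell(|y_\alpha(z)|+r)^2$. The product runs over the subcritical factors of $P$.
\item[\textbf{(ii)}] $\G(x,z)\asymp|x-z|^2/\mu(B(z,|x-z|))$, and $\G(x,z)\,d\mu(z)\lesssim|x-z|^{2-d}dz$.
\item[\textbf{(iii)}] For $u\in C_0^\infty(\R^d)$, $\int|U|u^2d\mu\lesssim K_R(U)\int(|\nabla u|^2+R^{-2}u^2)\,d\mu$.
\item[\textbf{(iv)}] On $\R^4$, $K_\infty(W_a)<\infty$ and $K_\infty(\one_{\{|q|>R\}}W_a)\to0$ as $R\to\infty$. For $R\ge2$ we have $K_R(R^{-1}\omega(y_\alpha))\lesssim1/\ln R$. The means of $\omega(y_\alpha)$ and $|W_a|$ over balls of radius $R\geq2$ are $O((R\ln R)^{-1})$ and $O((R\ln R)^{-2})$, respectively.
\end{enumerate}
\end{lem}

\begin{proof}
Each factor of $P$ is comparable to $1$ or to $\ell(y_\alpha)$. On $B(z,r)$,
\[
\frac{\ell(|y_\alpha(z)|+r)}{1+\ln(1+2r/|y_\alpha|)}\le\ell(y_\alpha)\le\ell(|y_\alpha(z)|+r).
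\]
All powers of the denominator have bounded means over the ball. This gives (i).

In particular $P(z)^2r^d\lesssim\mu(B(z,r))$. Hence $e^{-\sigma\cL}|U|\le Ce^{C\sigma\Delta}|U|$ pointwise. Integrating the heat kernel bounds in $\sigma$ gives (ii). The pointwise bound also gives $\|(\cL+R^{-2})^{-1}|U|\|_\infty\lesssim K_R(U)$. Schur's test then bounds the operator $|U|^{1/2}(\cL+R^{-2})^{-1}|U|^{1/2}$ by $CK_R(U)$, which is (iii).

Since $\omega\in L^4(\R^2)$ and $\omega=O(|y|^{-1}\ell(y)^{-1})$ at infinity,
\[
\|e^{\sigma\Delta}\omega\|_\infty\lesssim\varpi(\sigma):=\min\{\sigma^{-1/4},\,\sigma^{-1/2}\ell(\sigma)^{-1}\}.
\]
A Gaussian on $\R^4$ is dominated by a product of Gaussians in $y_\alpha$ and $y_\beta$. So \eqref{Wb} gives $\|e^{\sigma\Delta}|W_a|\|_\infty\lesssim\varpi(\sigma)^2$, and $\varpi^2$ is integrable on $(0,\infty)$. For $|q|>R$, one factor in each term of \eqref{Wb} is $O(1/R)$. The bound for $\one_{\{|q|>R\}}W_a$ is therefore $C\varpi\min\{\varpi,R^{-1}\}$, whose integral tends to zero. The remaining claims follow from $\int_0^{R^2}\varpi\lesssim R/\ln R$ and from the bounds at $\sigma=R^2$.
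\end{proof}

\end{document}
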